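# On Sharifi's conjecture: exceptional characters and the prime 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shih and Wang proved that, for $p\ge5$, $p\nmid N\phi(N)$ and a primitive exceptional character, Sharifi's map $\varpi$ becomes an isomorphism after localization at the trivial zero. We determine its image and kernel integrally, for every prime $p$ and every tame level $N$. For odd $p$ the map is an isomorphism. For $p=2$ we construct a refined map using symbols of real cyclotomic units. It is surjective, and it is injective on non-exceptional components, but its kernel can have arbitrarily large rank. For primitive exceptional characters we express the kernel at $2$, and both halves of the Eisenstein quotient at odd $p$, in terms of class groups.

## 1. Introduction

We first fix notation. Let $p$ be any prime and let $N\ge1$ be prime to $p$. A *level* is an integer $M>4$ divisible by $p^2$. Let $\zeta_M=e^{2\pi i/M}$, let $L_M=\mathbb Q(\zeta_M)$ have real subfield $F_M$, and put $\Delta_M=(\mathbb Z/M)^\times/\pm1$. Set
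$$\Lambda_M=\mathbb Z_p[\Delta_M],\qquad H_M=H_1(X_1(M)(\mathbb C),\mathbb Z_p),\qquad S_M=K_2(\mathcal O_{F_M})\otimes\mathbb Z_p .$$
By Tate [Ta], $S_M=H^2(\mathcal O_{F_M}[1/p],\mathbb Z_p(2))$.

Hecke operators act on $H_M$ as the adjoints of the usual operators on cusp forms. The element $[a]\in\Lambda_M$ acts as $\langle a\rangle^{-1}$ on $H_M$ and as $\sigma_a$ on $S_M$. The Eisenstein ideal $I$ is generated by $T_\ell-1-\ell\langle\ell\rangle$ for $\ell\nmid M$ and $U_\ell-1$ for $\ell\mid M$. Omitting the subscript $M$ means taking the inverse limit over $M=Np^r$. With $c$ denoting complex conjugation, put
$$T=\varprojlim H_M/IH_M,\qquad T_c=T/(c-1)T .$$

We let $G_{\mathbb Q}$ act on $H_M$ through the model in which the cusp $0$ is rational. Let $\kappa$ be the cyclotomic character, and put $\varepsilon(\sigma)=\kappa(\sigma)[\sigma]^{-1}\in\Lambda^\times$. Fix decomposition and inertia groups $D_\ell\supset I_\ell$. Let $\mathfrak p\subset\Lambda$ be the ideal generated by the $\varepsilon(\tau)-1$ with $\tau\in D_p$.

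For a character $\theta$ of the prime-to-$p$ part of $\Delta$, a subscript $\theta$ denotes the $\theta$-component. Put $\chi=\theta\omega^{-1}$, where $\omega$ is the Teichmüller character (trivial if $p=2$). We call $\theta$ *exceptional* if $\chi(D_p)=1$, or equivalently if $\mathfrak p\Lambda_\theta\ne\Lambda_\theta$.

For odd $p$, Sharifi's map $\varpi:T_c\to S$ sends the adjusted Manin symbol $[u,v]$ to the plus part of $\{1-\zeta_M^u,1-\zeta_M^v\}$.

**Conjecture 1.1** (Sharifi [Sh1, Sh2]). *For odd $p$, the map $\varpi:T_c\to S$ is an isomorphism.*

The surjectivity conjecture goes back to McCallum–Sharifi [MS]. Fukaya–Kato [FK], Wake–Wang-Erickson [WE] and Ohta [Oh2] obtained partial results for non-exceptional $\theta$. Now let $p\ge5$, $p\nmid\phi(N)$, and let $\theta$ be primitive and exceptional. Shih–Wang [SW] proved that $\varpi_\theta$ is an isomorphism after localization at $\mathfrak p$; their $H^-(1)/I^*H^-(1)$ is our $T^+\cong T_c$. Maksoud [Ma] showed, under a class group hypothesis, that $\varpi_\theta$ is injective if it is surjective. The prime $2$ is excluded from these works and from the conjecture itself.

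To include $p=2$, put $\eta_u=\sin(\pi u/M)/\sin(\pi/M)$ for $p\nmid u$. This is a $p$-unit whose square lies in $F_M$, and it lies in $F_M$ if $u$ is odd. Hence $\{\eta_u,\eta_v\}\in S_M$ is defined. Let $Z_M\subset S_M$ be generated by the $\{-1,\eta_u\}$, and put $\bar S_M=S_M/Z_M$. This quotient removes the sign ambiguity of $\eta_u$ as a function of $u\bmod M$. For odd $p$ it equals $S_M$. We show in Proposition 2.4 that the rule
$$[u,v]\longmapsto\{\eta_u,\eta_v\}\qquad(p\nmid uv),\tag{1.1}$$
applied to cycles, defines in the limit a map $\varpi:T_c\to\bar S$. For odd $p$ it is Sharifi's map.

Let $W\subset T$ be the closed submodule generated by the $(\sigma-1)(\tau-\varepsilon(\tau))T$ with $\sigma,\tau\in G_{\mathbb Q}$.

**Theorem 1.2.** *For all $p$ and $N$, the map $\varpi:T_c\to\bar S$ is surjective, and its kernel is the image of $W$. This kernel is killed by $2$ and by $\mathfrak p$. In particular, $\varpi$ is an isomorphism if $p$ is odd, and $\varpi_\theta$ is an isomorphism if $p=2$ and $\theta$ is not exceptional.*

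The second result computes $W$ for primitive characters. Let $K$ be the largest subfield of $L_N$ in which $p$ splits completely, and let $K^+$ be its real subfield. Let $A$ be the $p$-part of the narrow class group of $\mathcal O_K[1/p]$, modulo the image of $1+c$. Let $\xi_\theta\in\Lambda_\theta$ be the Kubota–Leopoldt series, normalized as in Section 5.

**Theorem 1.3.** *Suppose that $\theta$ is exceptional and that $\chi$ has conductor $N>1$. Then $W_\theta\cong A_{\chi^{-1}}$. Moreover:*

1. *If $p=2$, then $\ker\varpi_\theta\cong\big(\mathrm{Cl}(\mathcal O_{K^+}[1/2])/2\big)_{\chi^{-1}}$.*
2. *If $p$ is odd, then $T_\theta^+\cong S_\theta$ and $T_\theta^-\cong\Lambda_\theta/(\xi_\theta)\oplus A_{\chi^{-1}}$. The submodule $T_\theta^+$ is $G_{\mathbb Q}$-stable if and only if $A_{\chi^{-1}}=0$.*

Thus the Galois decomposition of $T_\theta$ found in [SW] after localization need not hold integrally. For odd $p$, the module $W$ also occurs in work of Oh and Sharifi described in [Sh2]. They found by computer a nonzero cyclic extra summand of $T_\theta^-$ for $p=5$ and $\mathbb Q(\sqrt{-599})$. This field has class number $25$, and $5^5=27^2+599\cdot2^2$, so Theorem 1.3 gives $\mathbb Z/5$.

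**Corollary 1.4.** *In Theorem 1.3, assume $p\ge5$ and $p\nmid\phi(N)$. The Eisenstein component of Hida's cuspidal Hecke algebra attached to $\theta$ is Gorenstein if and only if $A_\chi=A_{\chi^{-1}}=0$.*

This criterion is part of a conjecture of Maksoud [Ma]. He proved it for quadratic $\chi$, and derived the "only if" direction from the McCallum–Sharifi conjecture.

The last result shows that no other choice of map, or of $Z$, restores an isomorphism at $2$.

**Theorem 1.5.** *Let $p=2$ and $N=7\ell_1\cdots\ell_s$, with distinct primes $\ell_i\equiv1\pmod 8$. Suppose that $7$ and the $\ell_j$ with $j\ne i$ are squares modulo each $\ell_i$. Then $\dim_{\mathbb F_2}\ker\varpi\ge2^s-s-1$. If $s\ge3$, the $\Lambda$-module $T_c$ is not isomorphic to any quotient of $S$.*

For example, $\varpi$ is not injective for $N=7\cdot113\cdot233$.

The proof of Theorem 1.2 has three steps.

1. We construct $16\varpi$ using $K_2$ of a torus. We recover $\varpi$ by identifying the real Hilbert symbols of (1.1) with periods of Siegel units.
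2. We show that $T$ is a cyclic Galois module, using the unbounded denominators theorem [CDT]. This bounds $T/W$ from above. It plays the role of the study of $\mu$-type subgroups by Vatsal and Ohta [Oh2].
3. We prove surjectivity using Kolyvagin derivatives of cyclotomic units.

**Remark 1.6.** We do not address whether $\varpi$ is inverse to Sharifi's map $\Upsilon$. For imprimitive exceptional components at $2$, the kernel is determined by Theorem 1.2, but we do not express it in terms of class groups.

### 1.1. Outline

Section 2 constructs $\varpi$. Section 3 studies $S$ and $T$; its first subsection uses only the definition of the sign map from Section 2. Section 4 proves Theorem 1.2, and Section 5 proves the remaining results.

## 2. Sharifi's map

### 2.1. Modular symbols

Let $\mathcal L\subset\mathbb Q^2$ be a lattice of row vectors, and let $x\in\mathbb Q^2/\mathcal L$ have order $M$. Write $(\mathcal L,x)=(\mathbb Z^2g,(0,1/M)g)$ with $g\in GL_2^+(\mathbb Q)$. A path in the completed upper half plane then gives a path on $X_1(M)$, by applying $g$ and then $z\mapsto-1/Mz$. The symbol $[u,v]$ arises from $(\mathbb Z^2,(u/M,v/M))$ and the path $\{0,\infty\}$. With the path fixed, the standard maps act on pairs as follows.

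- The element $[a]$ multiplies $x$ by $a$.
- The operator $T_\ell$ or $U_\ell$ sums over the pairs $(\mathcal L',x')$ with $[\mathcal L:\mathcal L']=\ell$ and $x'$ a preimage of $x$ of order $M$.
- The projection $\pi_1:X_1(M\ell)\to X_1(M)$ replaces $\mathcal L$ by $\mathcal L+\mathbb ZMx$.
- For $\ell\nmid M$, a second map $\pi_2$ replaces $x$ by its prime-to-$\ell$ part.

We regard cusps as lines of column vectors. A *chain* is a sequence $\mathbf v_0,\dots,\mathbf v_n$ in the dual lattice such that each $(\mathbf v_{i+1},\mathbf v_i)$ is a positive basis.

For $\gamma\in\Gamma_1(M)$ there is a chain in $\mathbb Z^2$ from $\mathbf v_0=(0,1)^t$ to $\gamma\mathbf v_0$ whose second coordinates $u_i$ are prime to $p$. Indeed, in the Farey graph a vertex with $p\mid u$ can be bypassed through its neighbours. The class of $\gamma$ in $H_M$ is $\sum_i[u_{i+1},u_i]$.

Row reduction modulo any multiple $M'$ of $M$ gives
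$$\Gamma_1(M)=\left\langle\Gamma(M'),\ \begin{pmatrix}1&1\\0&1\end{pmatrix},\ \begin{pmatrix}1&0\\M&1\end{pmatrix}\right\rangle.\tag{2.1}$$
So $\Gamma(M')$ surjects onto $H_1(X_1(M),\mathbb Z)$, and $H\to H_M$ is onto.

### 2.2. Two Eisenstein homomorphisms

Write $\mathrm{tr}$ for transfer maps and for projections of group rings. Put $f_u=(1-\zeta_M^u)(1-\zeta_M^{-u})$. The next proof uses the method of Sharifi–Venkatesh [SV], as developed by Lecouturier–Wang [LW] and Xu (see [Sh2]). We include it to control the power of $2$.

**Lemma 2.1.** *The rule $[u,v]\mapsto4\{f_u,f_v\}$ defines a $\Lambda_M$-linear map $\Pi:H_M\to S_M$. It kills $IH_M$ and $(c-1)H_M$, and*
$$\mathrm{tr}\circ\Pi_{Mp}=\Pi_M\circ\pi_1,\qquad \mathrm{tr}\circ\Pi_{M\ell}=\Pi_M\circ(\pi_1-\pi_2)\quad(\ell\nmid M).\tag{2.2}$$

*Proof.* Let $\mathbb T=\mathcal L\otimes\mathbb G_m$ over $\mathbb Z$, with characters $z^{\mathbf v}$, and put $f_{\mathbf v}=(1-z^{\mathbf v})(1-z^{-\mathbf v})$. For a chain between two cusps, set
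$$\Theta_{\mathcal L}=\sum_i\{f_{\mathbf v_{i+1}},f_{\mathbf v_i}\}\in K_2(\mathbb Q(\mathbb T)).$$
On the subtorus $z^{\mathbf v_i}=1$, with coordinate $t$, both $f_{\mathbf v_{i\pm1}}$ restrict to $h=(1-t)(1-t^{-1})$. So the tame symbols telescope, leaving $h^2$ and $h^{-2}$ on the subtori of the two endpoints. The function $h$ is its own norm under $t\mapsto t^m$. Hence, for $\mathcal L'\subset\mathcal L$, the elements $\mathrm{tr}\,\Theta_{\mathcal L'}$ and $\Theta_{\mathcal L}$ have the same tame symbols.

An element with trivial tame symbols on all divisors of $\mathbb T$, vertical ones included, is a sum of symbols $\{\pm z^{\mathbf v},\pm z^{\mathbf v'}\}$. This follows from Milnor's exact sequence, applied twice, and from $K_2(\mathbb Z)=\langle\{-1,-1\}\rangle$. At a torsion point such symbols are killed by $2$.

Regard $x$ as a point of $\mathbb T(L_M)$, and suppose that it avoids the subtori of the endpoints. By the Gersten resolution we may specialize $\Theta_{\mathcal L}$ at $x$. Then $\Phi(\mathcal L,x)=2\,\mathrm{tr}_{L_M/F_M}\Theta_{\mathcal L}(x)$ depends only on the endpoints, and is additive in the path. Base change along the isogeny attached to $\mathcal L'\subset\mathcal L$ gives
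$$\Phi(\mathcal L,x)=\sum_{x'}\mathrm{tr}\,\Phi(\mathcal L',x'),\tag{2.3}$$
where $x'$ runs over the $G_{L_M}$-orbits of preimages of $x$.

Thus $\Phi$ defines a homomorphism on $\Gamma_1(M)$ that kills the stabilizers of the allowed cusps. A loop around any other cusp is a symbol $[a,a]$, with value $4\{f_a,f_a\}=0$. This defines $\Pi$. Its values lie in $S_M$ because $f_u$ is a $p$-unit for $p\nmid u$. It is clearly $\Lambda_M$-linear and invariant under $c:[u,v]\mapsto[-u,v]$.

For sublattices of prime index, (2.3) gives (2.2) and $\Pi U_\ell=\Pi$. Now let $\ell\nmid M$. Add the relations (2.3) for the $\ell+1$ lattices $\mathcal L''\supset\mathcal L$ of index $\ell$, and subtract the one for $\ell^{-1}\mathcal L\supset\mathcal L$. The points of order $M\ell$ cancel, leaving
$$\sum_{\mathcal L''}\Phi(\mathcal L'',x)=\Phi(\ell^{-1}\mathcal L,x)+\ell\,\Phi(\mathcal L,x).$$
This is the relation $T_\ell=1+\ell\langle\ell\rangle$ at $(\ell^{-1}\mathcal L,x)$. ∎

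Let $B_1,B_2$ be the periodic Bernoulli functions, and put
$$\xi_u=\frac M2\sum_{a\in\Delta_M}B_2(ua/M)[a]^{-1}.$$
For $0<a<M$ and $n=\lfloor ua/M\rfloor$, the coefficient of $[a]^{-1}$ in $\xi_u-u^2\xi_1$ is
$$-uan+\tfrac M2n(n+1)+\tfrac12au(u-1)+\tfrac M{12}(1-u^2)\in\mathbb Z_p.\tag{2.4}$$
Let $\mathfrak s_M$ be the $\mathbb Z_p$-span of the $\xi_u-u^2\xi_1$ with $p\nmid u$. It is an ideal of $\Lambda_M$. Put $Q_M=\Lambda_M/\mathfrak s_M$. For odd $p$, compare the next lemma with [Sh2].

**Lemma 2.2.** *Periods of Siegel units define a $\Lambda_M$-linear surjection $\Psi:H_M/IH_M\to Q_M$. It satisfies (2.2), and $\Psi\circ\sigma=\varepsilon(\sigma)\Psi$ for $\sigma\in G_{\mathbb Q}$.*

*Proof.* We use the basic properties of the Siegel functions $g_x$ [KL, Ch. 2]. Put $\omega_{\mathbb Z^2,x}=d\log g_x/2\pi i$, and extend this equivariantly to all pairs. Then $\widetilde\Psi=\sum_a[a]^{-1}\int\omega_{\mathcal L,ax}$ maps $H_1(Y_1(M),\mathbb Z_p)$ to $\mathbb Q_p[\Delta_M]$. The distribution relation for Siegel functions is (2.3) for $\widetilde\Psi$. So $\widetilde\Psi$ kills $I$ and satisfies (2.2).

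On $Y_1(M)$, the differentials used are the logarithmic derivatives of
$$g_a=q^{MB_2(a/M)/2}\prod_{n\ge1,\ n\equiv\pm a\ (M)}(1-q^n).$$
The $g_a^{12M}$ are units over $\mathbb Q$ on the model in which $\infty$ is rational. The Galois action on homology for that model is ours multiplied by $\langle\sigma\rangle^{-1}$. Kummer theory now gives the equivariance.

The periods over $\Gamma(12M^2)$ lie in $\Lambda_M$, and they span it. Otherwise some product $\prod g_a^{\lambda(a)}$, with $\lambda\not\equiv0\pmod p$, would have a $p$-th root of congruence level. That root has bounded denominators, so $\prod_{(n,M)=1}(1-q^n)^{\lambda(n)}$ would be a $p$-th power in $\mathbb F_p[[q]]$, which is false. By (2.1), the image of $\widetilde\Psi$ is $\Lambda_M+\mathfrak S$, where $\mathfrak S$ is spanned by the periods $o_u=\xi_u/\gcd(u,M)$ around the cusps.

It remains to show that $\Lambda_M\cap\mathfrak S=\mathfrak s_M$. For $p\mid u$ we have $\xi_u=p\sum_{pu'\equiv u}\xi_{u'}$. This expresses $o_u$ through terms $o_{u'}$ with smaller gcd and terms $po_{u'}$. By induction and Nakayama's lemma, $\mathfrak S=\mathfrak s_M+\mathbb Z_p\xi_1$. Finally, $\mathbb Z_p\xi_1\cap\Lambda_M=2M\mathbb Z_p\xi_1$ lies in $\mathfrak s_M$, as one sees by taking $u=1+M$. ∎

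### 2.3. Signs and the definition of $\varpi$

For $p=2$, the real Hilbert symbol defines
$$\mathrm{sgn}:S_M\to\Lambda_M/2,\qquad y\mapsto\sum_a(\sigma_ay)_\infty[a]^{-1}.$$
For odd $p$ let $\mathrm{sgn}=0$. Denote its kernel by $S_M^0$.

For $p=2$ we have $\mathrm{sgn}\{-1,\eta_u\}=\sum_a\lfloor ua/M\rfloor[a]^{-1}$. Modulo $2$, the number (2.4) is $n+(u-1)/2$, which equals $1$ for $u=1+M$. Hence $\mathrm{sgn}(Z_M)$ is the image of $\mathfrak s_M$, and we obtain $\mathrm{sgn}:\bar S_M\to Q_M/2$.

The transfers in (2.2) preserve $Z$. Indeed, by the distribution relations the norm of $\eta_u$ is a product of powers of the $\eta_v$ and of $f_1$. Also $\{-1,f_1\}=\mathrm{tr}\{-1,1-\zeta_M\}=0$, since $-1$ is a power of $\zeta_M$.

**Lemma 2.3.** *For $\gamma\in\Gamma_1(M)$ and a chain as in Section 2.1, put $y=\sum_i\{\eta_{u_{i+1}},\eta_{u_i}\}$. Then $16y=\Pi(\gamma)$, and $\mathrm{sgn}(y)=\Psi(\gamma)$ in $Q_M/2$.*

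*Proof.* The first equality follows from $f_u=f_1\eta_u^2$, since the cross terms telescope.

Let $p=2$. The Farey vertices with odd $u$ span a tree, so $\gamma\mapsto y\in\bar S_M$ is a homomorphism. It kills the two unipotent matrices in (2.1). We may therefore assume $\gamma\in\Gamma(24M^2)$.

Extend the chain by $\mathbf v_{i+n}=\gamma\mathbf v_i$, and write $\mathbf v_{i-1}+\mathbf v_{i+1}=k_i\mathbf v_i$. The $k_i$ are even. Fix $0<a<M$ prime to $M$, and put
$$n_i=\lfloor u_ia/M\rfloor,\qquad m_i=n_i+\tfrac12,\qquad t_i=u_ia/M-m_i.$$
For $x_1,x_2\notin\mathbb Z$, the variation of $\arg g_x/2\pi$ along $\{0,\infty\}$ is $B_1(x_1)B_1(x_2)$ [Br, Lemma 5]. Along a horocycle tending to $\infty$, it is $B_2(x_1)/2$ per unit length. Hence the coefficient of $[a]^{-1}$ in $\widetilde\Psi(\gamma)$ is
$$\sum_{i=0}^{n-1}\Big(t_it_{i+1}-\frac{k_i}2\big(t_i^2-\tfrac1{12}\big)\Big)=\frac12\sum t_i(Dt)_i+\frac1{24}\sum k_i,$$
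where $(Dt)_i=t_{i-1}+t_{i+1}-k_it_i$.

We have $Dt=-Dm$. Both sequences lie in $M^{-1}\mathbb Z$ and are periodic modulo $24M$, so the boundary terms in summation by parts are even. Modulo $2$, the coefficient is therefore
$$\sum\Big(m_im_{i+1}-\frac{k_i}2m_i^2\Big)+\frac1{24}\sum k_i\equiv\sum n_in_{i+1}+\sum n_i+\Big(\frac n4-\frac1{12}\sum k_i\Big).$$
The first sum on the right is the real symbol of $\sigma_ay$. The second comes from $\mathrm{sgn}(Z_M)$. So does the last term, which is an integer independent of $a$. ∎

Define maps to $S_M\oplus Q_M/2$ by $j=(16,\mathrm{sgn})$ on $\bar S_M$ and $\Omega=(\Pi,\Psi)$ on $H_M$. By Lemma 3.2 below, $S^0$ has no $2$-torsion. Hence $S^0\cap Z=0$, the kernel of $\mathrm{sgn}$ on $\bar S$ is $S^0$, and $j$ is injective on $\bar S$.

**Proposition 2.4.** *There is a unique $\Lambda$-linear map $\varpi:T_c\to\bar S$ with $j\varpi=\Omega$. Fix $M_0=Np^{r_0}$. For all large $M=Np^r$, the following holds: if $\gamma\in H$ and $y\in\bar S_M$ satisfy $j(y)=\Omega(\gamma_M)$, then $y$ and $\varpi(\gamma)$ have the same image in $\bar S_{M_0}$.*

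*Proof.* By Lemma 2.3, the finite sets $j^{-1}(\Omega(\gamma_M))$ are nonempty. By (2.2) they form an inverse system. Its limit is a single point $\varpi(\gamma)$. This map factors through $T_c$ because $\Omega$ does. Finally, the finite groups $\ker(j|_{\bar S_M})$ have inverse limit zero, so their images in $\bar S_{M_0}$ are eventually zero. ∎

Thus $\varpi$ is computed by applying (1.1) at a high level and transferring down. For odd $p$ it is $\Pi/16$, which is Sharifi's map.

## 3. Galois cohomology and the Eisenstein quotient

### 3.1. The module $S^0$

A continuous map $b$ from $G_{\mathbb Q}$ to a $\Lambda$-module is an *admissible cocycle* if
$$b(\sigma\tau)=\varepsilon(\tau)b(\sigma)+b(\tau)$$
and $b$ vanishes on $D_p$ and on $I_\ell\cap G_{L_N}$ for all $\ell\ne p$. Note that $I_\ell\cap G_{L_N}=I_\ell\cap G_{F_M}$ for levels $M=Np^r$.

**Lemma 3.1.** *The group of admissible cocycles with values in the Pontryagin dual $\Lambda_M^\vee$ is dual to $S_M^0$. Hence a $\Lambda_M$-module generated by an admissible cocycle has order at most $|S_M^0|$, and in case of equality the cocycle is universal. The map $\mathrm{sgn}:S_M\to\Lambda_M/2$ is onto, and so are the transfers on $S_M$ and $S_M^0$ between any two levels.*

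*Proof.* Put $U=\operatorname{Spec}\mathcal O_{F_M}[1/p]$ and $\mathcal D=\mathbb Q_p/\mathbb Z_p(-1)$. The map $\varepsilon^{-1}b$ is a cocycle in the usual sense, with values in the module induced from $\mathcal D$. By Shapiro's lemma, the admissible cocycles form the group $H^1_{(p)}(U,\mathcal D)$ of classes equipped with trivializations at the places above $p$. Since $H^1(\mathbb R,\mathcal D)=0$, there is an exact sequence
$$0\to\bigoplus_{v\mid\infty}\widehat H^0(\mathbb R,\mathcal D)\to H^1_c(U,\mathcal D)\to H^1_{(p)}(U,\mathcal D)\to0.$$
Its Artin–Verdier dual [Mi, II.3] is $0\to S_M^0\to S_M\to\Lambda_M/2\to0$. The transfer on $S^0_M$ is dual to an inclusion of groups of cocycles, so it is onto. The transfer on $S_M$ is then onto as well. ∎

**Lemma 3.2.** *If $p=2$, then $S^0$ is torsion-free.*

*Proof.* By Lemma 3.1, the rank of $S_M^0/2$ is at most the $2$-rank of the narrow class group of $F_M$ plus the number of primes above $2$. This is bounded in the tower by [FW]. So the torsion of $S^0$ is finite.

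It suffices to show that $S^\Gamma=0$, where $\Gamma\cong\mathbb Z_2$ is the Galois group of the tower over some $F_M$. The group $S^\Gamma$ is the cokernel of the map from $\varprojlim H^1(\mathcal O_{F_{M'}}[1/2],\mathbb Z_2(2))$ to its term at level $M$. The fields are totally real, so these terms are $H^0(F_{M'},\mathbb Q_2/\mathbb Z_2(2))$. For $M'=2^rN$ this group is cyclic of order $2^{r+1}$. The norm from the next level is multiplication by $1+(1+2^r)^2$, which is surjective. ∎

### 3.2. A Galois generator of $T$

Until Corollary 3.4, use the model $X$ of $X_1(M)$ on which Galois acts through $q$-expansions. Fix an embedding $\bar{\mathbb Q}\subset\bar{\mathbb Q}_p$ belonging to $D_p$. Represent $f\in H^1(X_{\bar{\mathbb Q}},\mu_{p^n})$ by a function $h$ whose divisor is divisible by $p^n$ and whose leading $q$-coefficient is $1$.

Let $\mathcal O$ be the ring of integers of a large enough $p$-adic field. Weierstrass preparation gives $h=\alpha Rh_0$, where $\alpha$ is constant, $R$ is a ratio of distinguished polynomials, and $h_0\in1+q\mathcal O[[q]]$. The Tate curve maps the open unit disc to $X$, so $R$ is a $p^n$-th power. Let $\delta(f)$ be the class of $h_0$ modulo $p^n$-th powers, and write
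$$-q\frac d{dq}\log\delta(f)=\sum_k a_k(f)q^k\pmod{p^n}.$$
Hecke operators act on $h$ by norms. They therefore act on the $a_k$ by the usual formulas in weight two.

**Proposition 3.3.**

1. *If $\delta(\sigma f)=1$ for all $\sigma\in G_{\mathbb Q}$, then $f=0$.*
2. *If $U_pf=f$, then the $a_k(f)$ lie in $\mathbb Z/p^n$ and determine $\delta(f)$.*

*Proof.* (1) Let $h$ be defined over a number field $k$, and let $y=h^{1/p^n}\in k((q))$. At every finite place $v$, the factorization above shows that $y\in\operatorname{Frac}\mathcal O_v[[q]]$. For $v\mid p$ this uses the hypothesis. For $v\nmid p$, the series $h_0$ is automatically a $p^n$-th power.

Multiply $y$ by a nonzero integer polynomial in the modular invariant so that it becomes integral over the ring of such polynomials. It is then holomorphic on the upper half plane. By normality of $\mathcal O_v[[q]]$, its coefficients are algebraic integers.

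The unbounded denominators theorem [CDT, Theorem 1.0.1] says that a form for a finite index subgroup of $SL_2(\mathbb Z)$, meromorphic at the cusps and with integer coefficients, has congruence level. It extends to algebraic integer coefficients by taking traces. So $f$ vanishes on a congruence subgroup, and $f=0$ by (2.1).

(2) The operator $U_p$ acts as the Coleman-type norm $(\mathcal Nh_0)(q^p)=\prod_{\zeta^p=1}h_0(\zeta q)$. Let $\pi$ be a uniformizer of $\mathcal O$, with residue field $\mathbb F$. For $i\ge1$, the operator $\mathcal N$ maps $1+\pi^iq\mathcal O[[q]]$ into $1+\pi^{i+1}q\mathcal O[[q]]$. So $\mathcal N-1$ is bijective on the kernel of reduction modulo $\pi$.

The quotient $1+q\mathbb F[[q]]$ is torsion-free, and $\mathcal N$ acts on it as the Frobenius on coefficients. Thus the $\mathcal N$-fixed classes modulo $p^n$-th powers inject into the Frobenius-fixed classes. By Hilbert's Theorem 90, the latter come from $1+q\mathbb F_p[[q]]$. This group has the topological $\mathbb Z_p$-basis $1-q^m$ with $p\nmid m$, and these series are fixed by $\mathcal N$. Hence $\delta(f)=\prod_{p\nmid m}(1-q^m)^{\lambda_m}$ with $\lambda_m\in\mathbb Z/p^n$. The formula $a_k=\sum_{m\mid k}m\lambda_m$ gives the claim. ∎

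**Corollary 3.4.** *There is an element $e$ that topologically generates $T$ over $\Lambda[G_{\mathbb Q}]$ and satisfies $\tau e=\varepsilon(\tau)e$ for all $\tau\in D_p$.*

*Proof.* Choose $p^n$ killing the finite group $H_M/IH_M$. The functional $a_1$ on $\operatorname{Hom}(H_M/IH_M,\mu_{p^n})$ is $D_p$-invariant. It defines an element $e_M\in H_M/IH_M$ on which $D_p$ acts by $\kappa$. In our original model, this action is by $\varepsilon$.

If $a_1(\langle d\rangle\sigma f)=0$ for all $d$ and $\sigma$, the Eisenstein relations give $a_k(\sigma f)=0$ for all $k$. Then $f=0$ by Proposition 3.3. So $e_M$ is a generator. The finite nonempty sets of such generators form an inverse system, and we take $e$ in its limit. ∎

**Lemma 3.5.** *The ideal $\mathfrak s$ kills $T$.*

*Proof.* Let $\lambda$ be a $\mathbb Q_p$-valued linear form on the Hecke algebra of $H_M$ with $\lambda(I)\subset\mathbb Z_p$. We must show that $\lambda(\xi_u-u^2\xi_1)\in\mathbb Z_p$ for $p\nmid u$.

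Consider the weight two form
$$G=\sum_{n\ge1}\lambda(T_n)q^n+\sum_{a\in\Delta_M}\lambda(\langle a\rangle)\,q\frac d{dq}\log g_a,$$
whose first summand is a cusp form. Since $T_n\equiv\sum_{d\mid n,\,(d,M)=1}d\langle d\rangle\pmod I$, the $q$-expansion of $G-\lambda(\xi_1)$ is integral. By the $q$-expansion principle for $p$-adic modular functions [Ka], $G-\lambda(\xi_1)$ takes integral values on all elliptic curves with a $\mu_{Np^\infty}$-structure.

Let $E=\mathbb G_m/q^{M\mathbb Z}$, let $x=q^u\zeta_N$, and let $\pi:E\to E/\langle x\rangle$ be the étale quotient map. The Weil pairing with $x$ gives the quotient a $\mu_M$-structure. Its $p$-part extends to the trivialization $\pi\circ[u^{-1}]$, whose differential pulls back to $u\,dt/t$. On this object, the Eisenstein series $q\frac d{dq}\log g_a$ has constant term $u^{-2}\frac M2B_2(ua/M)$. Hence $u^{-2}\lambda(\xi_u)-\lambda(\xi_1)$ is integral. ∎

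Put $b(\sigma)=(\sigma-\varepsilon(\sigma))e$ and $\beta(\sigma,\tau)=(\sigma-1)b(\tau)$. Let $P$ be the closed $\Lambda$-span of the $b(\sigma)$.

**Proposition 3.6.**

1. *We have $T=\Lambda e\oplus P$, with $\Lambda e\cong Q$ and $P=\ker\Psi$. The $\beta(\sigma,\tau)$ generate $W$.*
2. *We have $\mathfrak pW=0$ and $2W\subset(c-1)P$.*
3. *The map $b:G_{\mathbb Q}\to P/W$ is an admissible cocycle.*

*Proof.* (1) Since $\sigma b(\tau)=b(\sigma\tau)-\varepsilon(\tau)b(\sigma)$, the module $P$ is Galois stable. So $T=\Lambda e+P$, and Galois acts on $T/P$ by $\varepsilon$. The assertions follow from Lemmas 2.2 and 3.5.

(2) The Eichler–Shimura relation and Chebotarev's theorem give
$$(\sigma-1)(\sigma-\varepsilon(\sigma))=0\quad\text{on }T.\tag{3.1}$$
So $\sigma\mapsto1+\varepsilon(\sigma)-\sigma=\varepsilon(\sigma)\sigma^{-1}$ reverses products. Expanding this identity gives $\beta(\sigma,\tau)=-\beta(\tau,\sigma)$. Now expand both sides of $\beta(\sigma,\tau g)=-\beta(\tau g,\sigma)$. For all $g\in G_{\mathbb Q}$ we obtain
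$$(\varepsilon(g)-1)\beta(\sigma,\tau)=(\tau\sigma-\sigma\tau)b(g)=(g-1)\big(b(\sigma\tau)-b(\tau\sigma)\big).\tag{3.2}$$
Take $g\in D_p$, for which $b(g)=0$, and then $g=c$.

(3) Only the condition at $\ell\mid N$ needs proof. On the summand of $H_M$ where $U_\ell$ is invertible, let $\nu$ be the unramified character of $D_\ell$ sending Frobenius to $U_\ell$. On this summand,
$$(\sigma-\varepsilon\nu^{-1}(\sigma))(\tau-\nu(\tau))=0\qquad(\sigma,\tau\in D_\ell).$$
To check this, pass to the part belonging to a newform with Galois representation $V$, of determinant $\varepsilon$. By local-global compatibility [Ca], $U_\ell$ satisfies the characteristic polynomial of Frobenius on the coinvariants $V_{I_\ell}$. If $V_{I_\ell}$ is a line, the identity is immediate. If $V$ is unramified, it follows from the Cayley–Hamilton theorem.

On $T$ we have $\nu=1$. Applying the identity to $e$ gives
$$(\varepsilon(\tau)-1)b(\sigma)\equiv(\varepsilon(\sigma)-1)b(\tau)\pmod W,$$
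that is, $b(\sigma\tau)\equiv b(\tau\sigma)$. So $b|_{D_\ell}$ factors through $D_\ell^{\rm ab}$ modulo $W$. By local class field theory, the image of $I_\ell\cap G_{L_N}$ in $D_\ell^{\rm ab}$ is pro-$\ell$. Hence $b$ vanishes on it. ∎

## 4. The image and kernel of $\varpi$

Let $C_M$ be the Galois-stable group of units generated by the $\eta_u$ with $u$ odd and prime to $M$. Fix $M_0=Np^{r_0}$. Choose an odd $a\equiv1\pmod{M_0}$ such that $\gamma=\sigma_a$ generates the Galois group of the tower over $F_{M_0}$. For $M=Np^r$, put $F=F_M$, $d_r=[F:\mathbb Q]$ and $x=\eta_a$. The space $V=(F\otimes\mathbb Q_p)^\times/p$ has dimension $d_r+O(1)$.

**Lemma 4.1.** *The conjugates of $x$ span a subspace of $V$ of dimension $d_r-O(r)$.*

*Proof.* Call a family of abelian groups *small* if their tensor products with $\mathbb Z_p$ have $O(r)$ generators. This property passes to subquotients and extensions. By Iwasawa's formula and [FW], the class numbers of $L_M$ and $F$ have $p$-adic valuation $O(r)$.

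Work in $L_M^\times$ modulo roots of unity. Let $\mathcal C$ be generated by the nonzero $1-\zeta_M^u$. For $d\mid N$, let $\mathcal C_d$ be the Galois module generated by $1-\zeta_{dp^r}$. By the distribution relations, $\mathcal C/\sum\mathcal C_d$ is generated by the $1-\zeta_N^u$. For $d\ell\mid N$, the image of $\mathcal C_d$ in $\mathcal C/\mathcal C_{d\ell}$ is zero if $\ell\mid d$. Otherwise it is a cyclic module fixed by $\sigma_\ell$, hence small.

So $\mathcal C/\mathcal C_N$ is small, and so is $\mathcal C/(\gamma-1)\mathcal C_N$. The conjugates of $x$ generate $(\gamma-1)\mathcal C_N$. By [Si], the index of the circular units is the class number of $F$ times a bounded power of $2$. Hence these conjugates span a subspace of codimension $O(r)$ in $\mathcal O_F^\times/p$.

Finally, the $p$-th root of a unit that is trivial in $V$ generates an unramified extension of $L_M$. So $\mathcal O_F^\times/p\to V$ has kernel of dimension $O(r)$. ∎

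Put $U=\operatorname{Spec}\mathcal O_F[1/p]$. By duality, a character $\varphi:S_M\to\mathbb F_p$ is a class in $H^1_c(U,\mathbb F_p(-1))$. Let $\bar\varphi$ be its image in $H^1(U,\operatorname{Hom}(\mu_p,\mathbb F_p))$.

Let $\ell\nmid2aM$ split completely in $F(\mu_p)$, and let $\rho\in\mathbb F_\ell^\times$ have order $p$. For a prime $\lambda\mid\ell$ of $F$, define $\log_\lambda$ by $t^{(\ell-1)/p}\equiv\rho^{\log_\lambda t}\pmod\lambda$. The next computation combines the descent of Thaine and Kolyvagin with a use of Hilbert's Theorem 90 similar to that in [MS].

**Proposition 4.2.** *There are $y,y'\in C_{M\ell}$ such that, for every $\varphi$,*
$$\varphi(\mathrm{tr}\{y,y'\})=\pm\sum_{\lambda\mid\ell}\bar\varphi(\mathrm{Fr}_\lambda)(\rho)\,\log_\lambda(x)\,\log_\lambda(\gamma x).$$

*Proof.* Put $\eta(t)=t^{(1-a)/2}(t^a-1)/(t-1)$, so that $x=\eta(\zeta_M)$. Let $\tilde x=\eta(\zeta_{M\ell})$ and $y'=\eta(\zeta_{M\ell}^a)$. Since $\ell\equiv\pm1\pmod M$, these units are congruent to $x$ and $\gamma x$ at the primes above $\ell$. They have norm $1$ to $F$, because $\prod_j\eta(t\zeta_\ell^j)=\eta(t^\ell)$ and $\eta(t^{-1})=\eta(t)$.

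Let $F'/F$ be the subextension of degree $p$ of $F_{M\ell}/F$. It is totally ramified above $\ell$ and unramified outside $p\ell$. Choose a generator $\sigma$ of its Galois group that multiplies uniformizers above $\ell$ by $\rho$, to first order. Let $u,u'$ be the norms of $\tilde x,y'$ to $F'$. Write $u=\sigma\alpha/\alpha$, and set
$$y=\prod_{i=0}^{p-1}\sigma^i(u)^i=\alpha^p/\mathrm N_{F'/F}\alpha\in C_{M\ell}.$$
As $u'$ has norm $1$, the projection formula gives $\mathrm{tr}\{y,y'\}=pz$, where $z=\mathrm{tr}_{F'/F}\{\alpha,u'\}$.

The divisor of $\alpha$ is $\sigma$-invariant, and $u'$ is a unit of norm $1$. So $z$ has trivial tame symbols outside $p\ell$. Above $\lambda$ we have $\operatorname{ord}\alpha\equiv\log_\lambda x\pmod p$ and $u'\equiv\rho^{\log_\lambda\gamma x}$. Hence
$$\partial_\lambda z=\rho^{\pm\log_\lambda(x)\log_\lambda(\gamma x)}.$$

Compare the localization sequences for $\mathbb Z_p(2)$ and $\mu_p^{\otimes2}$ on $U$. The Bockstein and boundary maps anticommute. So the class of $pz$ in $H^2(U,\mu_p^{\otimes2})$ is, up to sign, the Gysin image of $(\partial_\lambda z)\in\bigoplus_\lambda\mu_p$. The dual of the Gysin map is restriction to the closed points, and this gives the formula. ∎

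**Theorem 4.3.** *The map $\varpi$ is surjective.*

*Proof.* By (2.2), Proposition 2.4 and Lemma 3.1, surjectivity for the tame level $N\ell$, with $\ell\nmid Np$, implies it for $N$. If $p=2$ we may therefore assume $7\mid N$.

Suppose that a nonzero character $\varphi:\bar S_{M_0}\to\mathbb F_p$ kills the image of $\varpi$. Composing with transfers, we regard it as a nonzero character at all higher levels. For $u,v$ prime to the level, $\{\eta_u,\eta_v\}$ is the value of (1.1) on the closed path $[u,v]+[v,1]+[1,u]$. By Lemma 2.3, (2.2) and Proposition 2.4, for all large $r$ and all $\ell\nmid M$ we have
$$\varphi\{C_M,C_M\}=0,\qquad\varphi\{C_{M\ell},C_{M\ell}\}=0.\tag{4.1}$$

*Case 1: $\bar\varphi\ne0$ over every $F_M$.* Put $k=F(\mu_p)$, and fix a generator of $\mu_p$. For $g\in G_k$ and $\delta\in\Delta_M$, let $a_\delta(g)\in\mathbb F_p$ be the value of the conjugate class $\delta\bar\varphi$. Let $t_\delta(g)$ be the value of the Kummer character of $\delta x$. Chebotarev's theorem, Proposition 4.2 and (4.1) give
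$$\sum_\delta a_\delta(g)\,t_\delta(g)\,t_{\delta\gamma}(g)=0\qquad(g\in G_k).$$

The function $a_\delta$ depends only on the image of $\delta$ in $\Delta_{M_0}$. Fix a nonzero value of the vector $(a_\delta(g))$. This restricts $g$ to a coset of a subgroup of bounded index. By Lemma 4.1 and Kummer theory, $(t_\delta(g))$ then runs over an affine subspace of $\mathbb F_p^{\Delta_M}$ of codimension $O(r)$.

The quadratic form $\sum a_\delta t_\delta t_{\delta\gamma}$ vanishes on this subspace, so its polar form has rank $O(r)$. On a coset of $\langle\gamma\rangle$ with $a_\delta\ne0$, the polar form has matrix $a_\delta(\gamma+\gamma^{-1})$. This matrix has rank at least $p^{r-r_0}-2$, a contradiction.

*Case 2: $\bar\varphi=0$ after enlarging $M_0$.* Then $\varphi=\varphi_p+\varphi_\infty$ is a sum of local symbols at the places above $p$ and $\infty$. For odd $p$ we have $\varphi_\infty=0$. We first reduce to this situation when $p=2$.

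The local symbols above $2$ define a map
$$\mathrm{loc}:S\to Y=\varprojlim\bigoplus_{v\mid2}H^2(F_v,\mathbb Z_2(2))\cong\Lambda/\mathfrak p.$$
Through $\varepsilon$, the ring $\Lambda/\mathfrak p$ is $\mathbb Z_2[\operatorname{Gal}(K/\mathbb Q)]/(1+c)$. It is torsion-free because $\sqrt{-7}\in K$. So $\mathrm{loc}$ kills $Z$, and $h=\mathrm{loc}\circ\varpi$ kills $W$.

The admissible cocycle $hb$ restricts to an unramified homomorphism $G_{L_N}\to Y$, which must be zero. Thus $hb$ factors through a finite group, and $hb(\sigma)=(\varepsilon(\sigma)-1)y_0$ for some $y_0\in Y\otimes\mathbb Q$. Taking $\sigma=c$ gives $y_0=-h(e)$. Hence $h(\sigma e)=h(e)$, and $h$ is $G_{\mathbb Q}$-invariant.

Both $\varphi$ and $\varphi_2$ kill $Z$, so $\varphi_\infty$ is a character of $Q/2$. The character $\varphi_\infty\Psi=\varphi_2\varpi$ is Galois invariant. By Lemma 2.2, $\varphi_\infty$ is then $\Delta$-invariant, so it is a multiple of the sum of all the real symbols. By Hilbert reciprocity we can absorb it into $\varphi_2$.

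Now $\varphi=\varphi_p\ne0$. The pairing $\varphi\{\cdot,\cdot\}$ on $V$ is perfect on at least one local factor. The number of factors is bounded, so the rank of the pairing is at least a fixed positive multiple of $d_r$. By Lemma 4.1 and (4.1), its rank is $O(r)$. This is again a contradiction. ∎

*Proof of Theorem 1.2.* We have $\mathrm{sgn}\circ\varpi=\Psi$ modulo $2$. So the preimage of $S^0$ in $T$ is $2\Lambda e+P$. This equals $(c-1)T+P$, because $b(c)=(c-1)e+2e$. By Theorem 4.3, $\varpi(P)=S^0$.

By Proposition 3.6(2), $\varpi(W)$ is killed by $2$. Hence it is zero, by Lemma 3.2 if $p=2$. We obtain surjections $(P/W)\otimes_\Lambda\Lambda_M\to S_M^0$. They are bijective by Proposition 3.6(3) and Lemma 3.1. Thus
$$\varpi:P/W\xrightarrow{\ \sim\ }S^0,\tag{4.2}$$
and $b:G_{\mathbb Q}\to P/W$ is the universal admissible cocycle. The kernel of $\varpi$ on $T$ is therefore $(c-1)T+W$. The remaining assertions follow from Proposition 3.6(2). ∎

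## 5. Galois structure at exceptional characters

### 5.1. Primitive characters

Let $\theta$ be as in Theorem 1.3. Put $\theta'=\chi^{-1}\omega$, $\mathcal O=\mathbb Z_p[\chi]$, $R=\Lambda_\theta/\mathfrak p$ and $R'=\Lambda_{\theta'}/\mathfrak p$. Through $\varepsilon$, both rings are components of $\mathcal O[\operatorname{Gal}(K/\mathbb Q)]/(1+c)$. Inversion in the group shows that $R\cong R'$ over $\mathcal O$.

By primitivity, $\xi_u$ has $\theta$-component zero unless $u$ is prime to $N$. For $u$ prime to $Np$ we have $\xi_u=[u]\xi_1$, and some $[u]-u^2$ is a unit of $\Lambda_\theta$. So $\mathfrak s_\theta$ is generated by the limit $\xi_\theta$ of the $\theta$-components of $\xi_1$. This is the series interpolating the values $-\frac12L(-1,\cdot)$.

*Proof of Theorem 1.3.* Choose $g\in G_{\mathbb Q}$ with $\chi(g)\ne1$, taking $g=c$ if $p$ is odd. Then $\varepsilon(g)-1$ is a unit in $\Lambda_\theta$ and in $\Lambda_{\theta'}$.

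*Step 1: cocycles.* Let $B$ be a finite module over $R$ or $R'$, with Galois action $\varepsilon$ or $\varepsilon^{-1}$. Its coboundaries form a copy of $B$, and the cocycles vanishing at $g$ form a complement. By inflation and restriction, the latter correspond to equivariant homomorphisms $G_K\to B$.

These homomorphisms are unramified at each $\ell\mid N$. Indeed, $I_\ell$ acts trivially on tame inertia by conjugation, whereas $\chi(I_\ell)\ne1$. So the cocycles that vanish at $g$ and on $D_p$, and are unramified outside $Np$, correspond to equivariant maps $A\to B$. By the universal property in (4.2),
$$(P/W)_\theta/\mathfrak p\cong R\oplus A_\chi,\qquad(P/W)_{\theta'}/\mathfrak p\cong R'\oplus A_{\chi^{-1}}.\tag{5.1}$$
Since $\mathfrak s$ kills $T$, it kills $R$. Hence $Q_\theta/\mathfrak p=R$.

*Step 2: an upper bound.* By (3.1), $T_\theta=T_\theta^1\oplus T_\theta^\varepsilon$, where $g$ acts by $1$ and $\varepsilon(g)$ respectively. By (3.2), $W_\theta=(g-1)P_\theta$. Proposition 3.6(1) and Lemma 3.5 then give
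$$T_\theta^1\cong(P/W)_\theta,\qquad T_\theta^\varepsilon\cong Q_\theta\oplus W_\theta.\tag{5.2}$$
The same holds for $\theta'$.

Subtracting (3.1) for $\sigma$ from (3.1) for $\sigma g$, the latter divided by $\varepsilon(g)$, shows that Galois acts on $W_\theta$ by $\varepsilon$. So $\beta(\cdot,g)$ is a cocycle as in Step 1, and its values generate $W_\theta$. We obtain a surjection $A_{\chi^{-1}}\to W_\theta$.

*Step 3: equality.* We use the fact, central to [BDP], that two Eisenstein families meet in weight one. Factor the diamond operators as $\langle\cdot\rangle_N\langle\cdot\rangle_p$. The partial Atkin–Lehner operator $w_N$ is compatible with the $p$-tower and exchanges the components $\theta$ and $\theta'$. Conjugation by $w_N$ fixes $\langle\cdot\rangle_p$, inverts $\langle\cdot\rangle_N$, and acts by
$$T_\ell\mapsto\langle\ell\rangle_N^{-1}T_\ell,\qquad U_p\mapsto\langle p\rangle_N^{-1}U_p,\qquad\sigma\mapsto\langle\sigma\rangle_N^{-1}\sigma .$$
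Since $\chi$ is primitive, we also have $U_\ell\cdot w_N^{-1}U_\ell w_N=\ell\langle\ell\rangle_p$ for $\ell\mid N$ [AL].

Modulo $\mathfrak p$ we have $\langle d\rangle_p=d^{-1}$, $\langle p\rangle_N=1$ and $\varepsilon=\langle\cdot\rangle_N$. So $w_N$ preserves $I+\mathfrak p$ and induces $T_\theta^\varepsilon/\mathfrak p\cong T_{\theta'}^1/\mathfrak p$. By (5.1) and (5.2),
$$R\oplus W_\theta\cong R'\oplus A_{\chi^{-1}}$$
as $\mathcal O$-modules. Hence $|W_\theta|=|A_{\chi^{-1}}|$, and the surjection of Step 2 is bijective.

*Step 4: odd $p$.* The isomorphisms in (2) are now (5.2) and (4.2). If $W_\theta=0$, then $T_\theta^+=P_\theta$ is stable. Conversely, suppose that $T_\theta^+$ is stable. It contains $b(c)$, hence the generators $\beta(\sigma,c)$ of $W_\theta$. Since $W_\theta\subset T_\theta^-$, we get $W_\theta=0$.

*Step 5: $p=2$.* The series $\xi_\theta$ has $\mu$-invariant zero [FW], so $Q_\theta$ is torsion-free. As $(c-1)e=b(c)-2e$, it follows that $(c-1)T_\theta\cap P_\theta=(c-1)P_\theta$. Hence $\ker\varpi_\theta=W_\theta/(c-1)P_\theta$.

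The module $(c-1)P_\theta$ contains $2W_\theta$ and is generated by the $\beta(\sigma,c)$. By (3.2),
$$(\varepsilon(g)-1)\beta(\sigma,c)=-2\beta(\sigma,g)-(\varepsilon(\sigma)-1)\beta(c,g).$$
So $(c-1)P_\theta=2W_\theta+\Lambda\beta(c,g)$. The kernel is therefore universal for those cocycles of Step 1 that are killed by $2$ and vanish at $c$. For these, $\varepsilon$ factors through $\operatorname{Gal}(K^+/\mathbb Q)$. Applying Step 1 over $K^+$, where vanishing at $c$ means splitting at infinity, gives (1). ∎

*Proof of Corollary 1.4.* Let $\mathfrak h_{\mathfrak m}$ be the component in question. By (5.1) and (5.2), the minimal number of generators of $H_{\mathfrak m}$ is
$$2+\dim_{\mathcal O/p}A_\chi/p+\dim_{\mathcal O/p}A_{\chi^{-1}}/p.$$
By Ohta's theory [Oh1] (see also [FK, §1]), $H_{\mathfrak m}$ is self-dual over $\Lambda_\theta$ and is an extension of $\operatorname{Hom}_{\Lambda_\theta}(\mathfrak h_{\mathfrak m},\Lambda_\theta)$ by $\mathfrak h_{\mathfrak m}$. So $\mathfrak h_{\mathfrak m}$ is Gorenstein exactly when $H_{\mathfrak m}$ is free of rank two. Comparing $\Lambda_\theta$-ranks, this holds exactly when $H_{\mathfrak m}$ has two generators. ∎

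### 5.2. Failure of injectivity at 2

*Proof of Theorem 1.5.* Let $k=\mathbb Q(\sqrt{\ell_1},\dots,\sqrt{\ell_s})$, with Galois group $\mathcal G$. The map $\mathrm{loc}:\bar S\to\Lambda/\mathfrak p$ of Section 4 is onto by Poitou–Tate duality, because $F_M$ has a real place. Theorem 4.3 and Lemma 3.5 then give $\mathfrak s\subset\mathfrak p$. As $2$ splits in $k$, the ring $\mathbb F_2[\mathcal G]$ is a quotient of $Q_M$ for some $M=2^rN$.

For $d\mid\ell_1\cdots\ell_s$, consider the $a\in\Delta_M$ that are squares modulo the $\ell_i\mid d$ and nonsquares modulo the other $\ell_i$. By Lemma 2.2, there is a class $f_d\in H^1(X_{\bar{\mathbb Q}},\mu_2)$ that becomes the Kummer class of $\prod_ag_a$ on a congruence cover. Let $w_d$ be an Atkin–Lehner matrix with top row $(d,1)$, and put $f=\sum_dw_d^*f_d$. The transformation law of the Siegel functions gives
$$\delta(f)=\prod_d\prod_{n,v}(1-\zeta_d^vq^n).$$
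Here $v$ runs over the squares in $(\mathbb Z/d)^\times$. The integer $n\ge1$ is prime to $M/d$ and is a nonsquare modulo each $\ell_i\nmid d$.

For $\langle t\rangle f$, squares and nonsquares are exchanged, for both $v$ and $n$, at those $\ell_i$ modulo which $t$ is a nonsquare. Since $2$ is a square modulo every $\ell_i$, the product and its conjugates are fixed by $\mathcal N$. Thus $U_2f=f$ by Proposition 3.3(1).

Let $\nu_i$ be the indicator function of the nonsquares modulo $\ell_i$. Put $\rho_i(m)=\sum_v\zeta_{\ell_i}^{vm}$, summed over the nonzero squares $v$. Modulo $2$, this is $\rho_i(1)+\nu_i(m)$ if $\ell_i\nmid m$, and $0$ otherwise. Let $n_0$ be the prime-to-$M$ part of $n$, and let $\mathrm d(n_0)$ be its number of divisors. Then
$$a_n(f)=\sum_{\substack{mm'=n\\(m',14)=1}}\prod_i\big(\rho_i(m)+\nu_i(m')\big)=\mathrm d(n_0)\prod_i\big(\rho_i(1)+\nu_i(n_0)\big)=\mathrm d(n_0)\prod_i\rho_i(1).$$
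For the second equality, note that a term vanishes if $\ell_i$ divides both $m$ and $m'$. Moving the full power of $\ell_i$ from $m$ to $m'$ does not change the other factors, by our residue hypotheses. The two resulting $i$-th factors add up to $\rho_i(1)+\nu_i(n_0)$. For the third equality, $\mathrm d(n_0)$ is odd only when $n_0$ is a square.

The same formula holds for $\langle t\rangle f$, and its conjugate holds for $\sigma f$. Modulo $2$, the numbers $\mathrm d(n_0)$ are the Eisenstein eigenvalues with trivial diamond action. By Proposition 3.3, $f$ is killed by $I$ and fixed by $\Delta_M$ and $G_k$. The conjugates of $\prod_i\rho_i(1)$ form a basis of $\mathcal O_k/2$, so $f$ generates a free $\mathbb F_2[\mathcal G]$-module.

Dually, $\mathbb F_2[\mathcal G]$ is a Galois quotient of $T$ on which $\Delta$ and $c$ act trivially. The image of $W$ in it is the square of the augmentation ideal, of dimension $2^s-s-1$. By Theorem 1.2, this proves the first assertion.

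Finally, admissible cocycles with values in $\mathbb F_2$ are quadratic characters of conductor dividing $N$. Hence $\dim S^0\otimes_\Lambda\mathbb F_2\le s+1$, and so $\dim S\otimes_\Lambda\mathbb F_2\le s+2$. On the other hand, $\dim T_c\otimes_\Lambda\mathbb F_2\ge2^s$, which exceeds $s+2$ for $s\ge3$. ∎
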